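\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\acal}{\mathcal A}
\newcommand{\lcal}{\mathcal L}
\newcommand{\rcal}{\mathcal R}
\newcommand{\ucal}{\mathcal U}
\newcommand{\bx}{\mathbf x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Generic analytic domains are spectrally determined]{Generic convex analytic plane domains are spectrally determined in this class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
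The Dirichlet (resp.\ Neumann) spectrum is shown to be one-to-one, up to congruence, on an open dense set of strictly convex real analytic plane domains. Near the disk, an open dense set of analytic domains is spectrally determined among \emph{all} analytic domains. No symmetry is assumed. The main step is that the wave invariants of finitely many iterates of one generic bouncing ball orbit determine the Taylor series of the boundary at both endpoints. We also remove the hypothesis on the third derivative from the theorems of Zelditch and of Hezari--Zelditch on symmetric domains.
\end{abstract}

\maketitle
\refstepcounter{section}

By an analytic domain we mean a bounded connected open set $\Omega\subset\R^2$ with real analytic boundary. Hezari and Zelditch \cite{HZ21} showed that a generic centrally symmetric analytic domain is determined by its Laplace spectrum among domains of the same kind. The purpose of this article is to dispense with the symmetry. We fix the Dirichlet or the Neumann boundary condition once and for all, and `isospectral' refers to this choice.

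Some notation is needed for the statements. A bouncing ball orbit $\gamma$ runs back and forth along a segment in $\Omega$ which is normal to $\partial\Omega$ at both ends. After a similarity the ends are $(0,\pm\frac12)$, and near them the boundary consists of two arcs
$$\Gamma_\pm:\quad y=\pm\big(\tfrac12+f_\pm(x)\big),\qquad f_\pm(x)=\sum_{n\ge2}f_{\pm,n}x^n .$$
We call $f=(f_+,f_-)$ the \emph{pair} of $\gamma$. It is defined up to the group $G$ of order four generated by $f\mapsto f^*=(f_-,f_+)$ and $f\mapsto\check f$, where $\check f(x)=f(-x)$. The linear Poincar\'e map of an orbit $\gamma$ is denoted by $P_\gamma$, and $\gamma$ is non-degenerate if $1$ is not an eigenvalue of $P_\gamma$. The length of $\gamma$ is \emph{simple} if it is isolated in the length spectrum and no closed generalized ray other than $\gamma$ and its reversal has this length. Rays gliding along the boundary are counted here.

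For $1\le N\le\infty$, let $\acal_{L,N}$ be the class of simply connected analytic domains, convex or not, such that:
\begin{enumerate}
\item there is a bouncing ball orbit $\gamma$ of length $2L$;
\item for each positive integer $r\le N$, the iterate $\gamma^r$ is non-degenerate and its length $2rL$ is simple.
\end{enumerate}

\begin{theo}\label{MAIN}
There exist an integer $N\ge3$ and a non-zero $G$-invariant polynomial $Q$ over $\Q$, in finitely many of the $f_{\pm,n}$, with the following property. If $\Omega,\Omega'\in\acal_{L,N}$ are isospectral and the pair $f$ of $\Omega$ satisfies $Q(f)\neq0$, then $\Omega$ and $\Omega'$ are congruent.
\end{theo}

For convex domains the length $L$ need not be prescribed. Strictly convex will mean of positive curvature.

\begin{theo}\label{CONVEX}
The strictly convex analytic domains contain a subset $\ucal$, open in the $C^\infty$ topology and dense in the analytic topology, such that any two isospectral members of $\ucal$ are congruent.
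\end{theo}

Near the disk, no generic condition has to be imposed on the second domain. Let $\kappa$ denote the curvature. One has $|\partial\Omega|\int\kappa^2ds\ge4\pi^2$, with equality for disks.

\begin{theo}\label{DISK}
There is $\varepsilon_0>0$ with the following property. Let $\Omega$ be a simply connected analytic domain with $|\partial\Omega|\int\kappa^2ds<4\pi^2+\varepsilon_0$. Suppose that its diameter is attained by only one segment, and that the pair of this segment satisfies $Q(f)\ne0$. Then every analytic domain isospectral to $\Omega$ is congruent to $\Omega$.
\end{theo}

The two conditions on the diameter are open and dense (Remark \ref{GENREM}).

The polynomial $Q$ that we construct vanishes on symmetric pairs. These are covered by two further results. Say that a series, or a pair, has \emph{infinite type} if its coefficients generate a field of infinite transcendence degree over $\Q$.

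\begin{theo}\label{TYPE}
If $\Omega,\Omega'\in\acal_{L,\infty}$ are isospectral and the pair of $\Omega$ has infinite type, then $\Omega$ and $\Omega'$ are congruent.
\end{theo}

A generic centrally symmetric strictly convex analytic domain satisfies the hypotheses on $\Omega$ (Remark \ref{GENREM}). It is therefore determined in $\acal_{L,\infty}$, a class defined without reference to symmetry. When both domains are symmetric, two iterates suffice and there is no condition on the coefficients of degree $\ge3$.

\begin{theo}\label{SYM}
Let $\Omega,\Omega'\in\acal_{L,2}$ be both centrally symmetric, or both symmetric under the reflection which exchanges the ends of the orbit. Suppose that $\operatorname{tr}P_\gamma\notin\{-2,-1,0\}$. If $\Omega$ and $\Omega'$ are isospectral, they are congruent.
\end{theo}

This is the main theorem of \cite{HZ21} with its hypothesis $f_+'''(0)\ne0$ deleted.\footnote{The traces $-2,-1$ and the degenerate trace $2$ make up the bad set of \cite{HZ21}. The trace $0$ is not listed there, but the proof in \cite{HZ21} divides by the diagonal entry of the inverse Hessian of $\gamma^2$, which vanishes at this value.} That hypothesis is the one which excludes the ellipses there.

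Whether generic analytic domains are spectrally determined is the motivating problem of Zelditch's paper \cite{Z09}. Domains with the two symmetries of an ellipse were treated in \cite{CdV,Z00,ISZ}. Those with an up-down or a dihedral symmetry were treated in \cite{Z09}, and the centrally symmetric ones in \cite{HZ21}. In each case the competing domain has the same symmetry, and it is suggested in \cite{Z09} that a single orbit may not suffice otherwise. Near the disk, De Simoi, Kaloshin and Wei \cite{DKW} proved length spectral rigidity under axially symmetric deformations, and Hezari and Zelditch \cite{HZ22} proved that ellipses of small eccentricity are determined among all smooth domains. We know of no earlier open set of analytic domains on which the spectrum was shown to be injective.

The proofs in \cite{Z09,HZ21} use the terms with the most derivatives in each wave invariant, and these do not separate $f_+$ from $f_-$. We use instead that the invariants are rational functions over $\Q$. An equality between the invariants of two pairs can then be differentiated by any derivation of the field $\C$. This gives a linear functional equation, which forces the two domains to have the same loop length functions up to a change of variable. A second differentiation shows that the change of variable comes from an isometry. Theorem \ref{TYPE} follows, and Theorem \ref{MAIN} is deduced from it by an algebraic finiteness argument. The passage from algebraic independence to a linearized equation is familiar from Connelly's work on generic rigidity of frameworks \cite{Co}, and the functional equations are handled in the spirit of Abel's method in web geometry \cite{PP}. The cubic terms play a role in Proposition \ref{NINE} which extends their role in \cite{Z09}; see \cite{CG,W26} for related uses of higher terms of the quantum normal form of a Schr\"odinger operator.

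\begin{rema}
We do not prove that the spectrum is injective on all analytic domains. The proof gives no explicit $N$ or $Q$. Away from the disk we need a hypothesis on the lengths of the second domain, as in \cite{Z09,HZ21}, because orbits of equal length can interfere in the wave trace; see \cite{KV}.
\end{rema}

\section{Wave trace invariants of the iterates of a bouncing ball orbit}\label{WAVE}

In Sections \ref{WAVE}--\ref{SYMSECT} we dilate so that $L=1$. In algebraic statements, a pair may be any element of $(x^2\C[[x]])^2$.

\subsection{The length function}
The distance between the points of $\Gamma_+$ and $\Gamma_-$ with abscissas $x$ and $s$ is
$$\ell_f(x,s)=\sqrt{(x-s)^2+(1+f_+(x)+f_-(s))^2}.$$
Up to degree three it equals $1+\frac12(x-s)^2+f_+(x)+f_-(s)$. The orbit $\gamma^r$ is the critical point $0$ of
$$\lcal_r=\sum_{p\ \mathrm{even}}\big(\ell_f(x_p,x_{p-1})+\ell_f(x_p,x_{p+1})\big),\qquad p\in\Z/2r\Z .$$
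Let $H_r$ be its Hessian, and put
$$a_\pm=1+2f_{\pm,2},\qquad \tau=4a_+a_--2=\mu+\mu^{-1},\qquad z=\mu^r,\qquad c=\frac{z+1}{z-1}.$$
Then $\tau=\operatorname{tr}P_\gamma$, and $\det H_r=z+z^{-1}-2=-\det(I-P_\gamma^r)$ is a polynomial in $\tau$. In particular
\begin{equation}\label{DETS}
\det H_1=\tau-2,\qquad \det H_2=(\tau-2)(\tau+2),\qquad \det H_3=(\tau-2)(\tau+1)^2 .
\end{equation}
We call $f$ \emph{non-resonant} if $\mu$ is not a root of unity.

If $\tau\ne\pm2$, choose $\nu$ with $\nu^2=\mu$ and put $a=\frac12(\nu+\nu^{-1})$, so that $a^2=a_+a_-\neq0$. Choose $\alpha_\pm$ with $\alpha_\pm^2=a/a_\pm$ and $\alpha_+\alpha_-=1$. Write $x_p=\alpha_\pm X_p$, where $+$ always goes with even $p$ and $-$ with odd $p$. The quadratic part of $\lcal_r$ becomes $\sum(aX_p^2-X_pX_{p+1})$. For $z\ne1$ the inverse of its Hessian has the entries $C_{|p-q|}$, where
\begin{equation}\label{COV}
C_p=\frac{\nu^p+z\nu^{-p}}{(\nu-\nu^{-1})(z-1)}\quad(0\le p\le 2r),\qquad C_0=\frac{c}{\nu-\nu^{-1}} .
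\end{equation}
We write $\la\,\cdot\,\ra$ for the formal Gaussian mean with covariance $hH_r^{-1}$, computed by Wick's rule.

\subsection{The trace formula}
Let $k$ be the frequency and put $h=i/k$, so that $e^{ik\ell}=e^{-\ell/h}$. With $\eta=\sqrt{1-\xi^2}$, the rising and falling waves are
$$U^\uparrow\varphi=\int e^{-(x\xi+y\eta)/h}\varphi(\xi)\,d\xi,\qquad U^\downarrow\varphi=\int e^{-(x\xi-y\eta)/h}\varphi(\xi)\,d\xi .$$
Let $B_\pm u$ be the restriction to $\Gamma_\pm$ of $u$ in the Dirichlet case, and of $(\pm\partial_y-f_\pm'\partial_x)u$ in the Neumann case. Near $x=\xi=0$, the operators $J_\pm^{\uparrow}=B_\pm U^{\uparrow}$ and $J_\pm^{\downarrow}=B_\pm U^{\downarrow}$ are elliptic semiclassical Fourier integral operators. The operators
$$K_+=J_+^\uparrow(J_-^\uparrow)^{-1},\qquad K_-=J_-^\downarrow(J_+^\downarrow)^{-1}$$
carry boundary data across one link. Stationary phase in $\xi$ shows that, up to a common sign, their kernels are
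\begin{equation}\label{KERNEL}
(2\pi h)^{-1/2}e^{-\ell_f(x,s)/h}\,\mathcal K_\pm(x,s,h),\qquad \mathcal K_\pm(0,0,0)=1 .
\end{equation}
Together they form an operator $K$ on $\Gamma_+\cup\Gamma_-$. Put
$$Z_r=\tfrac12\Tr K^{2r}=\Tr(K_+K_-)^r,$$
where the trace is microlocalized at the orbit.

Let $\Delta$ be the positive Laplacian and $w_\Omega(t)=\Tr\cos t\sqrt\Delta$. We use three standard facts \cite{GM,PS}.
\begin{itemize}
\item The positive singularities of $w_\Omega$ are lengths of closed generalized rays.
\item Suppose that a length $T$ is isolated and that all closed rays of length $T$ are transversal to the boundary. Then the singularity at $T$ is that of the trace of the geometrical optics parametrix, microlocalized near these rays.
\item Let $\hat\rho$ be a narrow cutoff equal to $1$ near $T$. An oriented non-degenerate orbit of length $T$, with primitive length $T^\#$ and Poincar\'e map $P$, contributes to $\int\hat\rho e^{ikt}w_\Omega\,dt$ a leading term of modulus $\frac12T^\#|\det(I-P)|^{-1/2}$. An orbit and its reversal contribute equally.
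\end{itemize}
The following is the monodromy form of the trace formula; compare \cite{SZ,ISZ,Z09}.

\begin{prop}\label{TRACE}
Let $T$ be an isolated length, and suppose that each closed ray of length $T$ is the $r$-th iterate of a bouncing ball orbit, possibly degenerate. With $Z_r=\frac12\Tr K^{2r}$ microlocalized near the set of these orbits,
$$\int\hat\rho(t)e^{ikt}w_\Omega(t)\,dt=\frac1{2ir}\,\partial_kZ_r+O(k^{-\infty}).$$
\end{prop}

\begin{proof}
All identities are microlocal near the orbits. Let $\Pi$ send boundary data to the wave which enters $\Omega$ with these data. For data on $\Gamma_+$ it is $U^\downarrow(J_+^\downarrow)^{-1}$. Then $B\Pi=I+K$. The Fourier transform over $t>0$ of $\cos t\sqrt\Delta$ is $-ikR$, with $R=(\Delta-k^2)^{-1}$. In terms of the free outgoing resolvent $R_0$, the geometrical optics parametrix is
$$R=R_0-\sum_{m\ge0}\Pi(-K)^mBR_0 ,$$
where only finitely many terms matter for bounded times.

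A dot will denote $\partial_k$. We have $(\Delta-k^2)\dot\Pi=2k\Pi$. By Green's formula, $2kR_01_\Omega\Pi-\dot\Pi$ is given in $\Omega$ by layer potentials of the Cauchy data of $\dot\Pi$. Such layer potentials are waves entering $\Omega$. Hence $2kR_01_\Omega\Pi=\dot\Pi+\Pi Y$, where $Y$ is the sum of a pseudodifferential operator and a Fourier integral operator associated with one link. By cyclicity of the trace,
$$2k\Tr1_\Omega(R-R_0)=-\sum_{m\ge0}\Tr\,(-K)^m\big(\dot K+(I+K)Y\big).$$
The terms containing $Y$ telescope to $-\Tr Y$, which involves at most one link. The part with $2r$ links is therefore $\Tr K^{2r-1}\dot K=\frac1r\partial_kZ_r$. Multiplying by $-i/2$ gives the formula.
\end{proof}

For a single orbit with $\gamma^r$ non-degenerate, stationary phase gives
\begin{equation}\label{ZR}
Z_r\sim\frac{i^{-n_r}e^{2irk}}{|\det H_r|^{1/2}}\,W_r(f),\qquad W_r(f)=1+\sum_{j\ge1}w_{r,j}(f)h^j,
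\end{equation}
where $n_r$ is the Morse index of $H_r$. The operator $\partial_k$ is injective on such series. So on $\acal_{1,N}$ the spectrum determines $|\det H_r|$, $n_r$ mod $4$ and $W_r(f)$ for $r\le N$. If $N\ge2$ it also determines $\tau$, by \eqref{DETS}.

\subsection{Dependence on the boundary}
Give the coefficient $f_{\pm,n}$ the \emph{weight} $n-2$. For series in the $x_p$ and $h^{\pm1}$, give $x_p$ the \emph{grade} $1$ and $h$ the grade $2$. A superscript $\ge3$ means that the terms of degree at most two are omitted. Let $V_p(x_p,x_{p+1},h)$ be the series $-\ell_f^{\ge3}/h+\log\mathcal K_\pm$ of the $p$-th link. It has positive grade, its form depends only on the parity of $p$, and $W_r=\la\exp\sum_pV_p\ra$.

\begin{lemm}\label{STRUCT}
\begin{enumerate}
\item[(a)] The invariant $w_{r,j}$ is a $G$-invariant polynomial over $\Q$ in $1/\det H_r$ and finitely many $f_{\pm,n}$. It is thus defined for complex pairs.
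\item[(b)] Its monomials have even weight at most $2j$. The part of weight $2j$ is the coefficient of $h^j$ in $\big\la\exp\big(-\frac2h\sum_pf_\pm^{\ge3}(x_p)\big)\big\ra$.
\item[(c)] The derivative of $W_r$ with respect to $f_+$, in a direction $v=O(x^3)$, is
$$-\frac{2r}h\la v(x_0)\Phi_f\ra,\qquad \Phi_f=\Theta(x_{-1},x_0,x_1,h)\exp\sum_pV_p .$$
Here $\Theta$ is a power series with constant term $1$, independent of $r$ and $v$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) The amplitudes $\mathcal K_\pm$ are computed from the kernels of the operators $J$ by symbolic inversion and stationary phase. In the Neumann case we drop a factor $1/h$ from each $J$, since it cancels. The principal symbols and the Hessian determinants which occur then equal $\pm1$ at the origin. So the coefficients of $\mathcal K_\pm$ are polynomials over $\Q$ in the $f_{\pm,n}$. Now apply Wick's rule. The construction commutes with the reflections in both axes, which gives the $G$-invariance.

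(b) Replace $x,\xi,h,f_{\pm,n}$ by $\varepsilon x,\varepsilon\xi,\varepsilon^2h,\varepsilon^{2-n}f_{\pm,n}$. A monomial of weight $m$ in $w_{r,j}h^j$ is multiplied by $\varepsilon^{2j-m}$. On the other hand, apart from a constant, the phase of $J_+^\uparrow$ becomes
$$x\xi+f_+(x)\eta_\varepsilon+\frac{\eta_\varepsilon-1}{2\varepsilon^2},\qquad\eta_\varepsilon=\sqrt{1-\varepsilon^2\xi^2},$$
and its amplitude becomes $1$ or $-\eta_\varepsilon+\varepsilon^2f_+'\xi$. The other three operators are similar. So the rescaled $W_r$ is a power series in $\varepsilon^2$. At $\varepsilon=0$ the $\xi$-integral is Gaussian, and \eqref{KERNEL} is exactly $(2\pi h)^{-1/2}\exp(-[\frac12(x-s)^2+f_+(x)+f_-(s)]/h)$, up to the factor $e^{ik}$. This proves (b).

(c) Both sides are rational in the coefficients, so we may take $f$ and $v$ real. The variation of $B_+u$ is $vB_+\partial_yu$, with the additional term $-v'\partial_xu|_{\Gamma_+}$ in the Neumann case. By Egorov's theorem,
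$$\delta J_+^{\uparrow}=(-h^{-1}vE^{\uparrow}+v'F^{\uparrow})J_+^{\uparrow},\qquad \delta J_+^{\downarrow}=(-h^{-1}vE^{\downarrow}+v'F^{\downarrow})J_+^{\downarrow},$$
with pseudodifferential operators of order zero which do not depend on $v$. The principal symbols of $E^\uparrow$ and $E^\downarrow$ at the origin are $1$ and $-1$. Hence
$$\delta Z_r=r\Tr\big[\big(-h^{-1}v(E^\uparrow-E^\downarrow)+v'(F^\uparrow-F^\downarrow)\big)(K_+K_-)^r\big].$$
Composing with a pseudodifferential operator changes only the amplitude of the first factor $K_+$. Finally, integrate the term with $v'$ by parts in $x_0$. Since $\partial_{x_0}\lcal_r$ vanishes at the origin, this does not affect the constant term of $\Theta$.
\end{proof}

\subsection{Dependence on the iterate}\label{ITER}
Wick's rule expresses our means as sums over graphs. Each vertex coming from a factor $V_p$ is summed over the links $0\le p\le2r-1$, and $\Theta$ sits on the first and last links. Split the sum according to the order and the parities of the links. Up to constants and powers of $z$ and $z-1$, what remains by \eqref{COV} is a sum of the form
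$$\sum_{0<p_1<\dots<p_m<2r-1}\nu^{e_1p_1+\dots+e_mp_m},\qquad e_i\in\Z,$$
with prescribed parities. By recursion on the upper limit, this is an entry of the $(r-1)$-st power of a triangular matrix with diagonal entries $\mu^{e_{i+1}+\dots+e_m}$, $0\le i\le m$. So, as a function of $r$, the contribution of each graph has the form
\begin{equation}\label{EXPPOLY}
(z-1)^{-M}\sum_{0\le i\le M,\ |j|\le M}\gamma_{ij}\,r^iz^j,
\end{equation}
where $M$ depends only on the graph.

Now let $f$ be non-resonant, and put
$$\rcal=\C[r,z,z^{-1},(z^2-1)^{-1}],\qquad \mathcal I=\{1,4,7,\dots\}.$$
The sequences $r^i\mu^{jr}$ are linearly independent on $\mathcal I$. An element of $\rcal$ is therefore determined by its values at the points $(r,\mu^r)$, $r\in\mathcal I$. The reason for avoiding multiples of $3$ will appear in Section \ref{DISKSECT}.

The \emph{loop function} $\psi_f(x)$ is the critical value of $\lcal_r-2r$ in $x_1,\dots,x_{2r-1}$, with $x_0=x$ fixed. To first order, the critical point is $X_p=X_0(\nu^p+z\nu^{-p})/(1+z)$. The inverse Hessian in $X_1,\dots,X_{2r-1}$ has the entries
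$$\frac{(\nu^p-\nu^{-p})(z\nu^{-q}-z^{-1}\nu^q)}{(\nu-\nu^{-1})(z-z^{-1})},\qquad p\le q .$$
Formal stationary phase in these variables gives
\begin{equation}\label{ONEDIM}
\la v(x_0)\Phi_f\ra=\frac{\int v(x)\,b_f(x,h)\,e^{-\psi_f(x)/h}dx}{\int e^{-\psi_f''(0)x^2/2h}dx},\qquad \psi_f''(0)=\frac{\mu-\mu^{-1}}{2a_-c},
\end{equation}
where $b_f$ is a power series with $b_f(0,0)=1$. The same summation as above shows that the coefficients of $b_f\exp(-\psi_f^{\ge3}/h)$ lie in $\rcal$. Taking the logarithm, we see that \emph{the coefficients of $\psi_f$ and $b_f$ lie in $\rcal$}.

\section{Domains without symmetry; Proofs of Theorems \ref{MAIN} and \ref{TYPE}}

A derivation $D$ of the field $\C$ acts on power series coefficientwise, and on rational functions over $\Q$ by the chain rule. Its values on a transcendence basis of $\C$ may be prescribed freely. In particular, if a series $u$ has infinite type, the series $Du$ span an infinite dimensional space.

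\subsection{The loop functions determine the boundary}

\begin{prop}\label{LOOP}
Let $f,g$ be non-resonant pairs with the same $\mu$, and let $f$ have infinite type. Suppose that $\psi_f=\psi_g\circ\chi$, where $\chi\in x\C[[x]]$ is independent of $r$. Then either $\chi'(0)=1$ and $g=f$, or $\chi'(0)=-1$ and $g=\check f$.
\end{prop}

\begin{proof}
Let $S_f(x,x')$ be the critical value of $\ell_f(x,s)+\ell_f(x',s)-2$ in $s$, and let $\sigma=\sigma_f(x,x')$ be the critical point. Then
\begin{equation}\label{SQUAD}
\sigma=\frac{x+x'}{2a_-}+\cdots,\qquad S_f=\frac1{2a_-}\Big(\frac\tau4(x^2+x'^2)-xx'\Big)+\cdots .
\end{equation}

\emph{Step 1: $S_f(x,x')=S_g(\chi(x),\chi(x'))$.} The quadratic parts agree, by \eqref{ONEDIM} and \eqref{SQUAD}. Suppose that the difference begins with a homogeneous polynomial $\Xi$ of degree $n\ge3$. Write
$$\Xi(X+Y,\mu X+\mu^{-1}Y)=\sum_j d_jX^jY^{n-j}.$$
Since $\Xi$ is symmetric, $d_{n-j}=\mu^{n-2j}d_j$. The loop function is the critical value of $\sum_{p=0}^{r-1}S_f(x_{2p},x_{2p+2})$, and to first order $x_{2p}$ is proportional to $\mu^p+\mu^{r-p}$. The terms of degree $n$ in $\psi_f=\psi_g\circ\chi$ thus give
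$$0=\sum_{p=0}^{r-1}\sum_jd_j\mu^{pj+(r-p)(n-j)}=2\sum_{2j>n}d_j\frac{z^j-z^{n-j}}{\mu^{2j-n}-1}+d_{n/2}\,rz^{n/2},$$
where the last term is absent for odd $n$. So all $d_j$ vanish, and $\Xi=0$.

\emph{Step 2: the linearized identity.} Let $\omega_f(x,s)=(1+f_+(x)+f_-(s))/\ell_f(x,s)$, and put
$$\tilde\sigma=\sigma_g(\chi(x),\chi(x')),\qquad\omega=\omega_f(x,\sigma),\qquad\tilde\omega=\omega_g(\chi(x),\tilde\sigma),\qquad\xi=\partial_xS_f .$$
Apply a derivation $D$ to Step 1. Because $S_f$ and $S_g$ are critical values, the result is $F(x,x')+F(x',x)=0$, where
\begin{equation}\label{ABELREL}
F=\omega\,(Df_+)(x)-\tilde\omega\,(Dg_+)(\chi(x))-\xi\,\frac{(D\chi)(x)}{\chi'(x)}+\omega\,(Df_-)(\sigma)-\tilde\omega\,(Dg_-)(\tilde\sigma).
\end{equation}
This is a linear relation between series in $x$, in $x'$, in $\sigma$ and in $\tilde\sigma$, with coefficients independent of $D$.

\emph{Step 3: the case where $f_+$ has infinite type.} By \eqref{SQUAD}, $(x,\xi)$ are formal coordinates. The unit vector along the link is $(\xi-f_+'\omega,\omega)$. Solving for $\omega$ gives
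$$\omega=\frac{f_+'\xi+\sqrt{E-\xi^2}}E,\qquad E=1+f_+'(x)^2 .$$
The same formula for $g$, with $\xi/\chi'$ in place of $\xi$, gives $\tilde\omega$. So $\omega,\tilde\omega,\xi$ span the same $\C[[x]]$-module as
$$\sqrt{1-\xi^2/E},\qquad\sqrt{1-\xi^2/\tilde E},\qquad\xi,\qquad\text{where }\tilde E=\chi'^2\,\big(1+g_+'(\chi)^2\big).$$
If $E\ne\tilde E$, these three series are independent over $\C[[x]]$, as one sees from the coefficients of $1,\xi,\xi^2$. Lemma \ref{ABEL} of the Appendix, with $u_1=x$, then confines the series $Df_+$ to a finite dimensional space, which is impossible. Hence $E=\tilde E$. In other words, $\chi$ preserves arclength.

In particular $\chi'(0)=\pm1$. Replacing $(g,\chi)$ by $(\check g,-\chi)$ if necessary, we assume $\chi'(0)=1$ and show that $g=f$. By \eqref{SQUAD} the pairs have the same $a_-$, hence the same $a_+$. Suppose that $g_\pm-f_\pm=\delta_\pm x^n+\cdots$ with $n\ge3$. Then $E=\tilde E$ gives $\chi=x+O(x^{n+1})$, and the terms of degree $n$ in Step 1 read
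$$\delta_+(x^n+x'^n)+2\delta_-\Big(\frac{x+x'}{2a_-}\Big)^n=0 .$$
So $\delta_\pm=0$, and $g=f$ by induction.

\emph{Step 4: the case where $f_-$ has infinite type.} The coefficient of $(Df_-)(\sigma)$ in the relation of Step 2 equals $2$ at the origin. If $d\sigma\wedge d\tilde\sigma\not\equiv0$, Lemma \ref{ABEL} with $u_1=\sigma$ gives a contradiction as before. Hence $\tilde\sigma=\chi_-(\sigma)$ for an invertible series $\chi_-$. Differentiate Step 1 in $x$, and then use $(x,\sigma)$ as coordinates. This shows that
$$\ell_f(x,s)-\ell_g(\chi(x),\chi_-(s))$$
does not depend on $x$. By Step 1 again it vanishes. Its coefficient of $xs$ gives $\chi'(0)\chi_-'(0)=1$. Taking critical values in $x$ gives $S_{f^*}(s,s')=S_{g^*}(\chi_-(s),\chi_-(s'))$. Steps 2 and 3, applied to $f^*,g^*,\chi_-$, finish the proof.
\end{proof}

\subsection{From wave invariants to loop functions}

\begin{theo}\label{FORMAL}
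Let $f$ be a non-resonant complex pair of infinite type. If a complex pair $g$ satisfies $\tau(g)=\tau(f)$ and $W_r(g)=W_r(f)$ for all $r\in\mathcal I$, then $g\in Gf$.
\end{theo}

\begin{proof}
We use the same $\mu$ for all pairs $e\in Gf\cup Gg$. Let $\lambda_e$ be a square root of $2a_-(e)/(\mu-\mu^{-1})$, chosen to depend only on the number $a_-(e)$. By \eqref{ONEDIM} there is a unique series $\phi_e(y)=\lambda_ey+\cdots$ with coefficients in $\rcal$ such that
$$\psi_e(\phi_e(y))=y^2/2c .$$
After the substitution $x=\phi_e(y)$, the quotient in \eqref{ONEDIM} becomes a Gaussian mean $\la\,\cdot\,\ra_1$ in one variable $y$ of variance $ch$. The amplitude becomes $b_e(\phi_e(y),h)\phi_e'(y)/\lambda_e=\sum_jh^j\beta_{e,j}(y)$, with $\beta_{e,0}(0)=1$. Under this mean, multiplication by $h$ has the same effect as the operator
$$\mathcal H:\ y^n\mapsto\frac{y^{n+2}}{c\,(n+1)} .$$
Therefore
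\begin{equation}\label{TE}
\la v(x_0)\Phi_e\ra=\la T_ev\ra_1,\qquad T_ev=\Lambda_e(v\circ\phi_e),\qquad\Lambda_eu=\sum_{j\ge0}\mathcal H^j(\beta_{e,j}u).
\end{equation}
In the terminology of Section \ref{SEPSECT}, $\Lambda_e$ has order $0$ and symbol $\beta_{e,0}\ne0$. Since $\lambda_{\check e}=\lambda_e$, reflection gives $(T_{\check e}\check v)(y)=(T_ev)(-y)$.

Let $\mathcal E$ be the set of pairs of infinite type in $Gf\cup Gg$. Suppose that $e,e'\in\mathcal E$ and that $\chi=\phi_{e'}\circ\phi_e^{-1}$ has its coefficients in $\C$. Then $\psi_e=\psi_{e'}\circ\chi$, and Proposition \ref{LOOP} applies. Its second alternative is impossible, because $e'=\check e$ implies $\chi'(0)=\lambda_{e'}/\lambda_e=1$. So $e'=e$.

We may thus apply Lemma \ref{SEP} over $\F=\C(r,z)$, with the derivation $\partial_r+z\partial_z$. Its constants are $\C$, as one sees by putting $z=e^r$. We obtain $n_0\ge3$ such that
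\begin{equation}\label{NOREL}
\sum_{e\in\mathcal E}T_ev_e=0,\quad v_e\in x^{n_0}\C[[x]]\qquad\Longrightarrow\qquad v_e=0\ \text{ for all }e .
\end{equation}

Consider the field generated by the coefficients of $f$ and $g$ of degree less than $n_0$. If $g$ is not of infinite type, adjoin all its coefficients. This field has finite transcendence degree, so some derivation $D$ vanishes on it and has $Df\ne0$. Apply $D$ to $w_{r,j}(f)=w_{r,j}(g)$. By Lemma \ref{STRUCT} and \eqref{TE},
$$\la T_fDf_++T_{f^*}Df_-\ra_1=\la T_gDg_++T_{g^*}Dg_-\ra_1,\qquad r\in\mathcal I .$$
The series inside the brackets do not contain $h$, and $c\neq0$. So their even parts in $y$ agree. This says that
$$\sum_{\iota\in G}T_{\iota f}D(\iota f)_+=\sum_{\iota\in G}T_{\iota g}D(\iota g)_+\qquad\text{in }\rcal[[y]] .$$
Suppose that $Gf$ and $Gg$ are disjoint. After collecting equal terms, we have a relation as in \eqref{NOREL} in which, for $e\in Gf$, the series $v_e$ is a positive integer multiple of $De_+$. Hence $Df_+=Df_-=0$, a contradiction.
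\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{TYPE}}]
All iterates are non-degenerate, so the pairs are non-resonant. The spectrum determines $\tau$ and every $W_r$. By Theorem \ref{FORMAL}, the two boundaries share an arc after an isometry. Being closed connected analytic curves, they coincide.
\end{proof}

\subsection{Coefficients of degree at least nine}
Put
$$Q_0=\big(a_-^3f_{+,3}^2-a_+^3f_{-,3}^2\big)\prod_\pm\big(2a_\mp^3f_{\pm,3}+(3a_+a_--1)f_{\mp,3}\big).$$

\begin{prop}\label{NINE}
There is an integer $N_0\ge3$ with the following property. Suppose that $Q_0(f)\ne0$ and that $\mu^m\ne1$ for $1\le m\le2N_0$. If $g-f=O(x^9)$ and $W_r(g)=W_r(f)$ for all $r\le N_0$ in $\mathcal I$, then $g=f$.
\end{prop}

\begin{proof}
Suppose that $v=g-f$ begins in degree $n\ge9$. Integrating Lemma \ref{STRUCT}(c) along the segment from $f$ to $g$ gives
\begin{equation}\label{FTC}
\sum_\pm\la v_\pm(\alpha_\pm X_0)\,\Phi^\pm\ra=0 .
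\end{equation}
Here $\Phi^+$ and $\Phi^-$ are the averages of $\Phi_e$ and $\Phi_{e^*}$ over the segment, written in the variables $X_p$. The part $\Phi^\pm_d$ of grade $d$ has degree at most $3d$ in these variables. Its terms of degree $3d$ are
$$\frac1{d!}\Big(-\frac2h\sum_pt^\pm_pX_p^3\Big)^d,$$
where $t_p^\pm$ equals $t_\pm:=\alpha_\pm^3f_{\pm,3}$ for even $p$, and $t_\mp$ for odd $p$.

Let $0\le d\le3$ have the parity of $n$. The part of \eqref{FTC} of grade $n+d$ is
$$\sum_\pm\sum_{j=0}^d\alpha_\pm^{n+j}v_{\pm,n+j}\la X_0^{n+j}\Phi^\pm_{d-j}\ra=0 .$$
In a Wick pairing, at most $3(d-j)$ of the factors of $X_0^{n+j}$ are paired with $\Phi^\pm_{d-j}$. The others are paired among themselves, and by \eqref{COV} they produce at least $(n-3d)/2+2j$ factors $c$. Divide by $c^{(n-3d)/2}$, which is not zero for $r\le N_0$. What remains is a linear combination of contributions of graphs from a finite list independent of $n$. It therefore has the form \eqref{EXPPOLY}, with an absolute constant $M$.

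Take $N_0=3(M+1)(2M+1)$. Along $\mathcal I$, the sum in \eqref{EXPPOLY} satisfies a linear recurrence of order $N_0/3$, so it vanishes on all of $\mathcal I$. The numbers $\mu^{3j}$, $|j|\le M$, are distinct, so it vanishes identically in $r$ and $z$. We may now put $z=-1$, that is, $c=0$. The only pairings which survive have $j=0$ and join $X_0^n$ to $3d$ factors of $\Phi_d^\pm$. After removing a common non-zero constant we obtain
\begin{equation}\label{VDM}
A_+^d\,\alpha_+^nv_{+,n}+A_-^d\,\alpha_-^nv_{-,n}=0,\qquad A_\pm=\Big(\sum_pt_p^\pm C_p^3\Big)\Big|_{z=-1}.
\end{equation}

To compute $A_\pm$, we use the geometric sum
$$\sum_{p=0}^{2r-1}(\nu^p+z\nu^{-p})^3=(z^3-1)\frac{\nu^3+1}{\nu^3-1}+3z(z-1)\frac{\nu+1}{\nu-1}$$
and the same identity for $-\nu$. They give
$$(\nu-\nu^{-1})^3(A_+\pm A_-)=(t_+\pm t_-)\frac{(1\pm\nu)^3}{2(1\mp\nu^3)} .$$
The two fractions are non-zero, and their ratio is $(a+1)^2(2a-1):(a-1)^2(2a+1)$. Up to a common non-zero factor, therefore,
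$$A_\pm=2a^3t_\pm+(3a^2-1)t_\mp=\alpha_\mp^3\big(2a_\mp^3f_{\pm,3}+(3a_+a_--1)f_{\mp,3}\big).$$
Also $A_+^2-A_-^2$ is a non-zero multiple of $a^3(t_+^2-t_-^2)=a_-^3f_{+,3}^2-a_+^3f_{-,3}^2$. So $Q_0(f)\ne0$ means that $A_+A_-(A_+^2-A_-^2)\ne0$. The equations \eqref{VDM}, for $d=0,2$ or for $d=1,3$, then give $v_{\pm,n}=0$. This is a contradiction.
\end{proof}

\subsection{Reduction to finitely many conditions}

\begin{theo}\label{FINITE}
There are $N\ge3$ and a non-zero $G$-invariant polynomial $Q$ over $\Q$, divisible by $\det H_r$ for $r\le N$, with the following property. If $Q(f)\ne0$, $\tau(g)=\tau(f)$, and $W_r(g)=W_r(f)$ for all $r\le N$ in $\mathcal I$, then $g\in Gf$.
\end{theo}

\begin{proof}
Let $\mathbf f,\mathbf g$ be pairs whose coefficients are indeterminates. Let $\mathcal F$ consist of $\tau$ and of the $w_{r,j}$ with $r\in\mathcal I$, each multiplied by a power of $\det H_r$ which makes it a polynomial. In the countable ring $\Q(\mathbf f)[\mathbf g]$, let $\mathfrak a$ be the ideal generated by the differences $F(\mathbf g)-F(\mathbf f)$, $F\in\mathcal F$.

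For each $\iota\in G$ choose one coefficient of $\mathbf g-\iota\mathbf f$ of degree at most $8$, and multiply the four chosen coefficients. This gives finitely many products $Y$. They all vanish at $(f,g)$ if and only if $g-\iota f=O(x^9)$ for some $\iota$.

Let $\mathfrak p\supset\mathfrak a$ be a prime ideal. The quotient by $\mathfrak p$ is a countable integral domain of characteristic zero, so it embeds in $\C$. The image $f$ of $\mathbf f$ has algebraically independent coefficients, and so it is non-resonant and of infinite type. By Theorem \ref{FORMAL}, the image of $\mathbf g$ lies in $Gf$. Hence each $Y$ lies in $\mathfrak p$. Since $\mathfrak p$ was arbitrary, a power of each $Y$ lies in $\mathfrak a$. Clearing denominators, we find a non-zero $Q_1\in\Q[\mathbf f]$, a finite set $\mathcal F_0\subset\mathcal F$ and polynomial identities
$$Q_1(\mathbf f)\,Y^m=\sum_{F\in\mathcal F_0}q_{Y,F}(\mathbf f,\mathbf g)\big(F(\mathbf g)-F(\mathbf f)\big).$$

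Let $N\ge N_0$ bound the iterates which occur in $\mathcal F_0$. Let $Q$ be the product of the $G$-translates of $Q_0Q_1\prod_{r\le2N}\det H_r$. Under the hypotheses of the theorem, the identities show that $\iota g-f=O(x^9)$ for some $\iota\in G$. Proposition \ref{NINE} gives $\iota g=f$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{MAIN}}]
The spectrum determines $\tau$ and $W_r$ for $r\le N$. By Theorem \ref{FINITE} the boundaries share an arc after an isometry, and so they coincide.
\end{proof}

\section{Symmetric domains; Proof of Theorem \ref{SYM}}\label{SYMSECT}

Let $f,g$ be the two pairs. An orbit of simple length is preserved by each symmetry of the domain. So $f_-(x)=f_+(\epsilon x)$ and $g_-(x)=g_+(\epsilon x)$, where $\epsilon=-1$ in the centrally symmetric case and $\epsilon=1$ in the other. We write $f_n,g_n$ for the coefficients of $f_+,g_+$.

The spectrum determines $\tau=4a_+^2-2$. The sign of $a_+$ is found from the Morse index, by the argument of \cite{HZ21}. If $|a_+|>1$, then $n_1$ is $0$ or $2$ according to this sign. If $|a_+|<1$, the eigenvalues of $H_2$ are $2a_+\pm2,2a_+,2a_+$, and $n_2$ is $1$ or $3$. Hence $f_2=g_2$.

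In this section put $a=\epsilon a_+$, $b=2a^2-1$ and $X_p=\epsilon^px_p$. The hypotheses say that $a\notin\{0,\pm\frac12,\pm1\}$ and $b\ne0$. The exponent in Lemma \ref{STRUCT}(b) is $-\frac2h\sum_pf_+^{\ge3}(X_p)$. Inverting $H_1$ and $H_2$ gives $\la X_0X_p\ra=hC_p$, where now
\begin{equation}\label{C12}
(C_0,C_1)=\frac{\epsilon\,(a,1)}{2(a^2-1)}\quad(r=1),\qquad(C_0,\dots,C_3)=\frac{\epsilon\,(b,a,1,a)}{4a(a^2-1)}\quad(r=2).
\end{equation}

Let $2s+1$ be the lowest odd degree which occurs in $f_+$ or $g_+$. Replacing $g$ by $\check g$ if necessary, we may assume $f_{2s+1}g_{2s+1}\ge0$. Suppose $g\ne f$. Let $2t+1$ and $2u$ be the lowest odd and even degrees which occur in $g_+-f_+$. An index which does not exist is taken to be $\infty$. Then $t\ge s\ge1$, and $m=\min(u,s+t)$ is finite.

By Lemma \ref{STRUCT}(b), the monomials of $w_{r,m-1}$ have weight at most $2m-2$ and contain an even number of coefficients of odd degree. The only ones which can differ at $f$ and $g$ are thus $f_{2m}$ and, if $m=s+t$, the product $f_{2s+1}f_{2t+1}$. Both have top weight. If $m<s+t$, the equality $w_{1,m-1}(f)=w_{1,m-1}(g)$ gives $C_0^u(g_{2u}-f_{2u})=0$, which is false. So $m=s+t$, and for $r=1,2$ we get
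\begin{equation}\label{SYMEQ}
(2m-1)!!\,C_0^m(g_{2m}-f_{2m})=\theta\sum_p\la X_0^{2s+1}X_p^{2t+1}\ra\big|_{h=1}.
\end{equation}
Here $\theta=2f_{2s+1}(g_{2t+1}-f_{2t+1})$ if $t>s$, and $\theta=g_{2s+1}^2-f_{2s+1}^2$ if $t=s$. In both cases $\theta\ne0$.

By Wick's rule the mean in \eqref{SYMEQ} is $\sum_{l=0}^sM_lC_0^{m-2l}C_p^{2l+1}$, with positive integers $M_l$ which depend only on $s$ and $t$. Divide \eqref{SYMEQ} by $C_0^m$ and subtract the equations for $r=1$ and $r=2$. By \eqref{C12} the result is
\begin{equation}\label{RSUM}
\sum_{l=1}^sM_lR_l=0,\qquad R_l=1-b^{-2l}+2a\big(a^{-2l}-(a/b)^{2l}\big).
\end{equation}
We show that every $R_l$ has the sign of
$$R_1=\frac{2(a-1)(a+1)^3(2a-1)}{ab^2}\ne0 .$$
With $\beta=\log|b|$ and $\beta'=\log(|b|/a^2)$ we have
$$\rho_l:=\tfrac12|b|^lR_l=\sinh l\beta+2a\sinh l\beta' .$$
If $-\frac12<a<0$, then $\beta<0<\beta'$, and all $\rho_l$ are negative. Otherwise $a(2a+1)>0$, and $R_1$ has the sign of $(a^2-1)(4a^2-1)=b^2-a^2$. This is the sign of $\beta+\beta'$. The function $U_l(\beta)=\sinh l\beta/\sinh\beta$ is positive, even, and non-decreasing in $|\beta|$, and
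$$\rho_l=\rho_1U_l(\beta')+\sinh\beta\,\big(U_l(\beta)-U_l(\beta')\big).$$
Now $\beta$ and $\beta-\beta'=\log a^2$ have the same sign. So the last term is zero or has the sign of $\beta+\beta'$. This proves the claim, which contradicts \eqref{RSUM}. Hence $f=g$, and the domains are congruent. \qed

\section{Open denseness for convex domains; Proof of Theorem \ref{CONVEX}}\label{GENSECT}

In this section $L=L(\Omega)$ is the minimal width of the strictly convex domain $\Omega$. It is attained by a bouncing ball orbit, and $2L<|\partial\Omega|$. Let $\ucal$ consist of the strictly convex analytic domains such that:
\begin{enumerate}
\item[(i)] for each periodic orbit $\gamma$ of length at most $2L$ and each $r\le N$, the iterate $\gamma^r$ is non-degenerate and has simple length;
\item[(ii)] the pair of the bouncing ball orbit of length $2L$ satisfies $Q(f)\ne0$.
\end{enumerate}
For $\delta>0$, let $\mathcal X_\delta$ be the separable Banach space of maps $\R/2\pi\Z\to\R^2$ which extend holomorphically to the strip $|\operatorname{Im}\theta|<\delta$ and continuously to its closure.

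\subsection{Openness and density}

\begin{prop}\label{OPENDENSE}
The set $\ucal$ is open in the $C^\infty$ topology. For every $\delta$ it is dense among the strictly convex embeddings in $\mathcal X_\delta$.
\end{prop}

\begin{proof}
We begin with a compactness statement. Let $\Omega_j\to\Omega$ in $C^\infty$, and let $\gamma_j$ be periodic orbits of $\Omega_j$ whose lengths tend to $T$. If the longest link of $\gamma_j$ tends to $0$, the orbits run monotonically around the boundary and the ratio of chord to arc tends to $1$. Then $T$ is a positive multiple of $|\partial\Omega|$. Otherwise, along a subsequence, some link converges to a chord of $\Omega$. The trajectory through this chord has finitely many reflections in finite time \cite{Ha}. By continuity, a subsequence of $\gamma_j$ has a fixed number of reflections and converges to a periodic orbit of length $T$.

\emph{Openness.} Let $\Omega\in\ucal$ and $\Omega_j\to\Omega$. Orbits $\gamma_j$ of length at most $2L(\Omega_j)$ subconverge to an orbit $\gamma$ of length at most $2L(\Omega)$. For $r\le N$, the iterates $\gamma_j^r$ are then eventually non-degenerate. Consider closed rays of $\Omega_j$ whose lengths tend to that of $\gamma^r$. By (i) they subconverge to $\gamma^r$ or its reversal. By the implicit function theorem they eventually equal $\gamma_j^r$ or its reversal. So (i) and (ii) hold for large $j$.

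\emph{Density.} We use the multi-jet transversality method of Petkov and Stoyanov \cite{PS}. Fix $s$ distinct parameter values. The jets of any given order of a curve at these values, together with its perimeter, define a submersion on the strictly convex embeddings in $\mathcal X_\delta$. Indeed, trigonometric polynomials are dense in $C^\infty$, and the differential of the perimeter is not supported in a finite set. By the parametric transversality theorem \cite{AR}, a residual set of curves avoids, at all $s$-tuples, any given countable union of submanifolds of codimension greater than $s$.

Consider one or two periodic orbits of given combinatorial type, with $s$ distinct vertices $\bx_1,\dots,\bx_s$ in all. The law of reflection, used once at each vertex, expresses the $s$ tangent lines in terms of the $\bx_i$. This defines a submanifold of codimension $s$. Each of the following events adds an analytic equation which does not vanish on any open part of it.
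\begin{itemize}
\item The orbit is degenerate. The curvatures enter only the diagonal of the Hessian of the length, each with a non-zero coefficient. So the determinant is a polynomial in the curvatures with non-zero top term.
\item Its length is a given multiple of the perimeter.
\item Two orbits, neither equal nor reverse to each other, have the same length. A chord determines its trajectory, so the two orbits do not use the same chords equally often. The functions $|\bx_i-\bx_j|$ are linearly independent on every open set, since they are analytic on the connected configuration space and have different singular sets.
\item The pair of a bouncing ball orbit is a zero of a given non-zero polynomial over $\Q$.
\end{itemize}
There are countably many such events, so a residual set of curves avoids them all. For these curves the length of each periodic orbit is isolated, by the compactness statement with $\Omega_j=\Omega$. They therefore belong to $\ucal$.
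\end{proof}

\begin{rema}\label{GENREM}
For bouncing ball orbits the transversality argument does not use convexity. So the conditions on the diameter in Theorem \ref{DISK} are dense. They are open because $Q\ne0$ makes the maximum non-degenerate.

The argument also applies to strictly convex curves with $\bx(\theta+\pi)=-\bx(\theta)$, if one counts vertices modulo $\pm1$. Let $\gamma$ be a bouncing ball orbit through the centre. The independent functions are now $|\bx_i\pm\bx_j|$ and $|\bx_i|$, and a periodic orbit whose length is identically that of $\gamma^r$ uses only the chord of $\gamma$. So for a residual set of such curves, all iterates of $\gamma$ are non-degenerate with simple lengths, and the $f_{+,n}$ are algebraically independent. Theorem \ref{TYPE} applies to these domains.
\end{rema}

\subsection{The width is a spectral invariant on $\ucal$}
The next lemma uses the translation argument familiar from the study of shortest billiard trajectories; see \cite{BB}.

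\begin{lemm}\label{WIDTH}
A periodic orbit which coincides with its reversal has length $T\ge2L$.
\end{lemm}

\begin{proof}
The orbit runs through each of its chords in both directions. So the chords form a connected graph of total length at most $T/2$. Choose a spanning tree and orient its edges $e_i$ away from a root. The vertices lie in a translate of the Minkowski sum $\sum_i[0,e_i]$. The set $\overline\Omega-\overline\Omega$ contains the disk of radius $L$, so $\overline\Omega$ contains a segment of length $L$ in every direction. Hence the vertices lie in a translate of $\lambda\overline\Omega$, where $\lambda=\sum|e_i|/L\le T/2L$.

At the $j$-th vertex $\bx_j$ the velocity changes by $-m_j\mathbf n_j$, where $\mathbf n_j$ is the outer normal and $m_j>0$. Then $\sum m_j\mathbf n_j=0$. If $\mathsf h$ is the support function of $\Omega$, summation by parts gives
$$T=\sum m_j\,\mathbf n_j\cdot\bx_j=\sum m_j\,\mathsf h(\mathbf n_j).$$
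The first sum is unchanged by translating the vertices, so it is at most $\lambda$ times the second. Thus $\lambda\ge1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{CONVEX}}]
Let $\Omega,\Omega'\in\ucal$ be isospectral, and suppose that their widths satisfy $L<L'$. The wave trace is singular at $2L$, so $\Omega'$ has a periodic orbit $\gamma'$ of this length.

The orbit $\gamma'$ is primitive. Otherwise, by (i) for $\Omega'$, the trace would be singular at $2L/j$ for some $j\ge2$. Then $\Omega$ would have an orbit of that length, and its $j$-th iterate would contradict the simplicity of $2L$.

By Lemma \ref{WIDTH}, $\gamma'$ differs from its reversal, so it contributes twice to the trace. The bouncing ball orbit $\gamma$ of $\Omega$ contributes once. Comparing leading terms at $2rL$ gives
$$|\det(I-P_{\gamma'}^r)|=4\,|\det(I-P_\gamma^r)|\ne0,\qquad r=1,2,3 .$$
Let $\tau,\tau'$ be the traces of $P_\gamma,P_{\gamma'}$. The factorizations \eqref{DETS} hold for every matrix of determinant one, and they give $|\tau'+2|=|\tau+2|$ and $|\tau'+1|=|\tau+1|$. So $\tau'=\tau$, which contradicts the equation for $r=1$.

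Hence $L=L'$. Both domains lie in $\acal_{L,N}$, and Theorem \ref{MAIN} applies.
\end{proof}

\section{Nearly circular domains; Proof of Theorem \ref{DISK}}\label{DISKSECT}

Two ingredients of this section come from \cite{MM,HZ22}: heat invariants keep the second domain near the disk, and there is no cancellation at an extremal length.

The heat trace determines the perimeter, the Euler characteristic and $\int\kappa^2ds$; see \cite[Section 2]{HZ22}. So an analytic domain $\Omega'$ isospectral to $\Omega$ is simply connected and satisfies the same inequality. Dilate so that both perimeters are $2\pi$. Then
\begin{equation}\label{NEAR}
\int(\kappa-1)^2ds<\varepsilon_0/2\pi .
\end{equation}
As $\varepsilon_0\to0$, curves satisfying \eqref{NEAR} tend to the unit circle in $C^1$, after a rigid motion.

\begin{lemm}\label{HEX}
There is $\delta>0$ such that the following holds for all sufficiently small $\varepsilon_0$. Let $r\le N$ be prime to $3$. In a simply connected analytic domain of perimeter $2\pi$ satisfying \eqref{NEAR}, every closed generalized ray with length within $\delta$ of $4r$ is a transversal orbit with $2r$ reflections.
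\end{lemm}

\begin{proof}
Otherwise, for some such $r$, there are domains tending to the disk in $C^1$ and closed rays $\bx_j(t)$, not of this kind, whose lengths tend to $4r$. Let $m_j=\bx_j\wedge\dot\bx_j$ be the angular momentum. It is continuous except at reflections, where it jumps by $o(1)$.

Suppose that $\inf|m_j|\to1$ along a subsequence. Then $m_j$ has constant sign and $|\bx_j|\to1$ uniformly. The angular velocity $m_j/|\bx_j|^2$ tends uniformly to $\pm1$. This gives $4r\in2\pi\Z$, which is false.

So each ray contains a chord whose distance from the origin is bounded away from $1$. Along a subsequence these chords converge to a chord of the disk. The successive reflections are then transversal and converge to those in the disk. Hence the rays subconverge to a periodic orbit of the disk with the same number $q$ of reflections, and $2q\sin(\pi p/q)=4r$ for some $1\le p\le q/2$. The sine is rational only for $p/q=\frac12$ and $p/q=\frac16$. In the second case $6$ divides $q=4r$, which is excluded. So $q=2r$, a contradiction.
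\end{proof}

Let $L,L'$ be the diameters of $\Omega,\Omega'$. Take $\varepsilon_0$ so small that $2rL$ and $2rL'$ are within $\delta$ of $4r$ for all $r\le N$, and that the segments realizing the diameters lie in the domains. A closed polygon with $2r$ sides inscribed in $\Omega'$ has length at most $2rL'$, with equality only if every side is a diameter. By Lemma \ref{HEX}, for $r\le N$ prime to $3$, the number $2rL'$ is the largest length within $\delta$ of $4r$, and the closed rays of this length are the $r$-th iterates of the diameters. This length is isolated, because an analytic function has finitely many critical values on a compact set. The same holds for $\Omega$.

\emph{The diameters of $\Omega'$ are non-degenerate.} By Proposition \ref{TRACE} and \eqref{KERNEL}, the singularity at $2L'$ is given by the $k$-derivative of a constant multiple of
$$k\iint e^{2ik\ell(s,s')}\mathcal K(s,s',k)\,ds\,ds' .$$
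Here $\ell$ is the distance between two boundary points, and $\mathcal K$ is a classical symbol of order zero. It is supported near the set where $\ell=L'$, and its leading term is positive on this set. At a point of this set the mixed derivative of $\ell$ is non-zero, so the Hessian has rank at least one. By the analytic splitting lemma, there are local coordinates in which $\ell=L'-u^2-v^{2m}$ with $m\ge1$, or $\ell=L'-u^2$. In the latter case put $m=\infty$.

The set of maxima thus consists of finitely many points and closed curves. Each contributes a non-zero multiple of $k^{1/2-1/(2m)}e^{2ikL'}$ to leading order, and the argument of the coefficient depends only on $m$. The terms with the largest $m$ cannot cancel. So $2L'$ is the largest singularity of the wave trace within $\delta$ of $4$. The same is true of $2L$, and hence $L'=L$. The diameter of $\Omega$ is non-degenerate since $Q(f)\ne0$, so the order of the singularity is $k^0$. Therefore $m=1$ at every diameter of $\Omega'$.

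\emph{There is only one of them.} Let $\tau_1,\dots,\tau_q$ be the traces of the Poincar\'e maps of the diameters of $\Omega'$, and let $\tau$ be the trace for $\Omega$. All the Hessians $H_r$ are negative definite. So all these traces exceed $2$, and the phases in \eqref{ZR} agree. The leading terms for $r=1$ and $r=2$ give
$$\sum_{i=1}^q\frac1{\sqrt{\tau_i-2}}=\frac1{\sqrt{\tau-2}},\qquad\sum_{i=1}^q\frac1{\sqrt{\tau_i-2}\sqrt{\tau_i+2}}=\frac1{\sqrt{\tau-2}\sqrt{\tau+2}} .$$
If $q\ge2$, the first equation forces $\tau_i>\tau$ for all $i$, and then the second fails. So $q=1$ and $\tau_1=\tau$.

It follows that $2rL$ is simple in both domains for all $r\le N$ in $\mathcal I$. The pairs of the two diameters therefore have the same $W_r$ for these $r$. By Theorem \ref{FINITE} and analyticity, $\Omega'$ is congruent to $\Omega$. \qed

\section{Appendix on two linear functional equations}

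\subsection{Abel's method}
The first lemma is a version, with variable coefficients, of the classical fact that a web has finite rank; see \cite{PP}.

\begin{lemm}\label{ABEL}
Let $u_1,\dots,u_m\in\C[[x,x']]$ vanish at $0$. Suppose that $du_1(0)\ne0$ and that $du_1\wedge du_i\not\equiv0$ for $i\ge2$. Let $\beta_{il}\in\C[[x,x']]$ be finitely many series, and suppose that the $\beta_{1l}$ are linearly independent over $\C[[u_1]]$. Then the tuples $(v_{1l})_l$ which occur in solutions of
$$\sum_{i,l}\beta_{il}\,v_{il}(u_i)=0,\qquad v_{il}\in\C[[u]],$$
form a finite dimensional space.
\end{lemm}

\begin{proof}
Let $\mathbb K$ be the fraction field of $\C[[x,x']]$, and let $X=(\partial_{x'}u_m)\partial_x-(\partial_xu_m)\partial_{x'}$. Then $Xu_m=0$ and $Xu_1\ne0$. Some monic differential operator in $X$, with coefficients in $\mathbb K$, annihilates all the $\beta_{ml}$. It can be built as a product of factors $X-(X\beta)/\beta$. Applying it removes the terms with $i=m$. We obtain an equation of the same form over $\mathbb K$ for the remaining $v_{il}$ and their derivatives. The coefficient of the highest derivative of $v_{1l}$ is $\beta_{1l}$ times a power of $Xu_1$.

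Remove $i=m-1,\dots,2$ in the same way. This leaves
$$\sum_l\beta_{1l}\,v_{1l}^{(d)}(u_1)=\sum_l\sum_{j<d}\beta'_{lj}\,v_{1l}^{(j)}(u_1),$$
where $d$ and $\beta'_{lj}\in\mathbb K$ do not depend on the solution. Complete $u_1$ to formal coordinates $(u_1,u')$, and expand in $\C((u_1))((u'))$. By the independence of the $\beta_{1l}$, finitely many coefficients in $u'$ suffice to solve for all the $v_{1l}^{(d)}$. So $(v_{1l})_l$ satisfies a fixed linear system of ordinary differential equations over $\C((u_1))$, solved for the highest derivatives. Its solution space has finite dimension.
\end{proof}

\subsection{A separation lemma}\label{SEPSECT}
Let $\F$ be a field with a derivation $\partial$ whose field of constants is $\C$. An operator $\Lambda$ on $\F[[y]]$ has \emph{order $j$} if it is given by
$$\Lambda y^n=\sum_{d\ge0}\lambda_d(n)\,y^{n+d},$$
where each $\lambda_d\in\F(n)$ is a rational function of degree at most $j$. Its \emph{symbol} is $\sum_d(n^{-j}\lambda_d)|_{n=\infty}\,y^d$. Under composition, orders add and symbols multiply. For example, if $\zeta\in y\F[[y]]$, then $\zeta\partial_y$ has order $1$ and symbol $\zeta/y$.

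\begin{lemm}\label{SEP}
Let $\Lambda_1,\dots,\Lambda_m$ have order $0$ and non-zero symbols. Let $\phi_1,\dots,\phi_m\in y\F[[y]]$ satisfy $\phi_i'(0)\neq0$, and suppose that $\phi_i\circ\phi_l^{-1}\notin\C[[x]]$ for $i\ne l$. Then there is $n_0$ such that
$$\sum_i\Lambda_i(v_i\circ\phi_i)=0,\qquad v_i\in x^{n_0}\C[[x]],$$
has only the zero solution.
\end{lemm}

\begin{proof}
Let $\partial$ act on coefficients, and put $\zeta_i=\partial\phi_i/\phi_i'$. If $\phi_i=\chi\circ\phi_l$, then $\zeta_i-\zeta_l=((\partial\chi)\circ\phi_l)/\phi_i'$. So the $\zeta_i$ are distinct.

The series $u_i=v_i\circ\phi_i$ satisfies $\partial u_i=\zeta_i\partial_yu_i$. Applying $\partial$ repeatedly to the equation therefore gives
\begin{equation}\label{SYSTEM}
\sum_i\Lambda_{ij}u_i=0\quad(0\le j<m),\qquad\Lambda_{i0}=\Lambda_i,\quad\Lambda_{i,j+1}=(\partial\Lambda_{ij})+\Lambda_{ij}\zeta_i\partial_y .
\end{equation}
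If $\beta_i$ is the symbol of $\Lambda_i$, then $\Lambda_{ij}$ has order $j$ and symbol $\beta_i(\zeta_i/y)^j$. By Vandermonde's formula, the determinant of these symbols is a non-zero series. Let $q$ be its order of vanishing.

Divide the $j$-th equation by $n^j$, and let the system act on $\big(y^n\F[[y]]/y^{n+q+1}\F[[y]]\big)^m$. This gives a matrix $\mathcal M(n)$ of fixed size, rational in $n$ and regular at $n=\infty$. The matrix $\mathcal M(\infty)$ is multiplication by the matrix of symbols, modulo $y^{q+1}$. By the Smith normal form, its kernel has dimension at most $q$. Hence $\dim\ker\mathcal M(n)\le q$ for all large $n$.

Call $n$ \emph{admissible} if $\ker\mathcal M(n)$ contains a vector whose coefficient of $y^n$ is not zero. This condition compares the ranks of two matrices which are rational in $n$. So either all large $n$ are admissible, or no large $n$ is. In the first case, take such vectors for $n,n+1,\dots,n+q$ and reduce them modulo $y^{n+q+1}$. They give $q+1$ independent elements of $\ker\mathcal M(n)$, which is impossible.

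So there is $n_0$ such that no $n\ge n_0$ is admissible. The order of vanishing of a non-zero solution of \eqref{SYSTEM} is admissible, and the lemma follows.
\end{proof}

\end{document}
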